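\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\poly}{poly}

\title{Optimal-Rate List-Recovery of Reed--Solomon Codes\\
with Linear List Size via Hilbert Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Reed--Solomon (RS) codes of rate $\Omega(\eps/\log 2\ell)$, with
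random evaluation points from a large field, are
$(1-\eps,\ell,2\ell/\eps)$-list-recoverable. This holds for every $\eps$, $\ell$
and block length $n$, even when $\ell$ is exponential in $n$. Up to an absolute
constant factor, no linear code of dimension at least two over such a field has a
better rate. This settles the rate in a theorem of Guo, Li, Shangguan, Tamo, and
Wootters, who obtained $\Omega\big(\eps/(\sqrt{\ell}\log(2/\eps))\big)$.

The same bound holds for random linear codes, which closes a gap of $\log n$ in
the exponent left by Hair and Sahai. We also deduce that $O(\log b)$ generic
projections determine every set of $b$ points in the plane. This is optimal, and
improves the bound $O(\log b\log\log b)$ of Matou\v{s}ek, P\v{r}\'iv\v{e}tiv\'y,
and \v{S}kovro\v{n}. The proofs study all tuples of polynomials, of any degree,
that repeat the coincidences in a given list of codewords.
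\end{abstract}

\section{Introduction}

Let $\alpha_1,\dots,\alpha_n$ be distinct elements of the finite field $\F_q$.
The \emph{$[n,k]$ Reed--Solomon (RS) code} on these points consists of the vectors
$(f(\alpha_1),\dots,f(\alpha_n))$ with $f\in\F_q[x]$ and $\deg f<k$. Its
\emph{rate} is $R=k/n$. In a \emph{random} RS code, $(\alpha_1,\dots,\alpha_n)$ is
uniform among the tuples of distinct elements.

\paragraph{List-Recoverability of RS Codes.}
A code in $\F_q^n$ is \emph{$(1-\eps,\ell,L)$-list-recoverable} if, for all sets
$S_1,\dots,S_n\subseteq\F_q$ of size at most $\ell$, at most $L$ codewords $c$
have $c_i\in S_i$ for at least $\eps n$ indices $i$. The case $\ell=1$ is
list-decoding. The lists have $\ell n$ places in total, and $\lceil\eps n\rceil$
places suffice to accommodate any one codeword. So the best output list size that
one can hope for is about $\ell/\eps$.

Guo, Li, Shangguan, Tamo, and Wootters \cite{GLSTW} proved that RS codes reach the
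list size $O(\ell/\eps)$ at rate
$\Omega\big(\eps/(\sqrt\ell\log(2/\eps))\big)$, well above the rate
$\Theta(\eps^2/\ell)$ of the Johnson bound. Later work
\cite{LMS,LS,BCDZ} reached rates close to $\eps$, but with larger lists, and only
for codes whose length is at least polynomial in $L$. At the opposite extreme,
Hair and Sahai \cite{HS} studied random linear codes of constant dimension. They
obtained list size $(1+\delta)\ell/\eps$ for all $\ell\le 2^{cn/\log n}$, and
showed that this fails for $\ell\ge 2^{Cn}$.

\paragraph{Motivating question.}
Given $n$, $\eps$ and $\ell$, with no assumption on their relative sizes, what is
the largest dimension of an RS code that is list-recoverable with output list size
$O(\ell/\eps)$? Over large fields, we answer this up to a constant factor.

\subsection{Contributions}

\paragraph{RS codes with the optimal rate.}
Our main result is the following.

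\begin{theorem}[RS codes with optimal list-recovery]\label{thm:main}
There is an absolute constant $c$ with the following property. For all
$\eps\in(0,1]$, all positive integers $\ell$ and $n$, and every prime power
$q\ge n\,(2\ell/\eps)^{c\ell/\eps}$, there is a
$(1-\eps,\ell,2\ell/\eps)$-list-recoverable RS code of length $n$ over $\F_q$ with
rate
\[
R\ \ge\ \frac{\eps}{c\log(2\ell)} .
\]
\end{theorem}

Compared with \cite{GLSTW}, the factor $\sqrt\ell\log(2/\eps)$ becomes
$\log(2\ell)$, and the field size is linear in $n$ rather than exponential. As in
\cite{GLSTW}, the field is exponentially large in $\ell/\eps$.
Theorem~\ref{thm:detailed} is a more precise version. It shows that a random RS
code has list size $(1+\delta)\ell/\eps$ whenever
$k-1\le\delta\eps n/(64\ln 16\ell)$. The next theorem shows that this condition
has the right dependence on $n$, $\eps$ and $\ell$, and also on $\delta$ for
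$\delta\ge6/\sqrt\ell$.

\begin{theorem}[Optimality]\label{thm:lower}
Let $\eps n\le n$ and $L$ be positive integers, and let $q>\binom{L+1}{2}$.
Suppose that a linear code of dimension $k\ge1$ in $\F_q^n$ is
$(1-\eps,\ell,L)$-list-recoverable. Then $k\le\eps n$, and the following hold.
\begin{enumerate}
\item[\rm(a)] If $L\le A\ell/\eps$, then
$(k-1)\lfloor\log\ell\rfloor\le\eps n\log(8A)$.
\item[\rm(b)] If $L\le(1+\delta)\ell/\eps$ with $6/\sqrt\ell\le\delta\le1/3$, then
$(k-1)\lfloor\frac12\log\ell\rfloor\le3\delta\eps n$.
\end{enumerate}
\end{theorem}

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.6}
\caption{List-recovery from radius $1-\eps$. The row for \cite{HS} concerns random
linear codes with $\eps$, $\delta$ and $k$ fixed. The other rows concern RS
codes.}\label{tab}
\begin{tabular}{|l||c|c|c|c|}
\hline
& List size $L$ & Rate $R$ & Length $n$ & Field size $q$\\
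\hline\hline
Johnson bound & $\poly(n)$ & $\Omega(\eps^2/\ell)$ & any & $n$\\ \hline
\cite{GLSTW} & $O(\ell/\eps)$ &
$\Omega\big(\frac{\eps}{\sqrt\ell\log(2/\eps)}\big)$ & any &
$2^{O(L+n\log L)}$\\ \hline
\cite{BCDZ} & $(\ell/\eps)^{O(1)}$ & $\eps/2$ & $\ge\poly(L)$ &
$O_{\ell,\eps}(n)$\\ \hline
\cite{HS} & $(1+\delta)\ell/\eps$ & $k/n$ & $\ge C\log\ell\log\log\ell$ &
large prime\\ \hline
This work & $(1+\delta)\ell/\eps$ &
$\Omega\big(\frac{\delta\eps}{\log2\ell}\big)$ & any &
$n\,(2\ell/\eps)^{O(\ell/(\delta\eps))}$\\ \hline
\end{tabular}
\end{table}

\paragraph{Extension to random linear codes.}
The bound for RS codes implies the same bound for random linear codes, with a
different constant.

\begin{theorem}\label{thm:linear}
Let $\eps,\delta\in(0,1]$, let $k-1\le\delta\eps n/(288\log2\ell)$, and put
$N=\lfloor(1+\delta)\ell/\eps\rfloor+1$. The column span of a uniformly random
matrix in $\F_q^{n\times k}$ is
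$(1-\eps,\ell,(1+\delta)\ell/\eps)$-list-recoverable, except with probability at
most $kN(\ell+1)^{nN}/q$.
\end{theorem}

Fix $\eps$, $\delta$ and $k\ge2$. By a union bound, once $q$ is large in terms of
$n$, a single random code works for all
$\ell\le\frac12\,2^{\delta\eps n/(288(k-1))}$. This replaces the exponent
$n/\log n$ of Hair and Sahai by $\Theta(n)$, which matches their lower bound.

\paragraph{Application to discrete tomography.}
The \emph{projection} of a finite multiset $P\subseteq\mathbb R^k$ along a vector
$v$ is the multiset $\{\langle v,p\rangle:p\in P\}$. Matou\v{s}ek,
P\v{r}\'iv\v{e}tiv\'y, and \v{S}kovro\v{n} \cite{MPS} asked how many fixed
projections are needed to determine every set of $b$ points in the plane. They
showed that $O(\log b\log\log b)$ suffice, while a cube construction shows that
more than $\log b$ are needed. We show that the answer is $\Theta(\log b)$.

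\begin{theorem}\label{thm:xray}
Let $\alpha_1,\dots,\alpha_n\in\mathbb R$ be algebraically independent over
$\mathbb Q$, where $n>16(k-1)\ln(16b)$. Every multiset of at most $b$ points in
$\mathbb R^k$ is determined by its projections along the $n$ vectors
$(1,\alpha_i,\dots,\alpha_i^{k-1})$.
\end{theorem}

\subsection{Related Work}

Table~\ref{tab} gives a quantitative comparison.

\paragraph{List-decoding of RS codes.}
For $\ell=1$, Ferber, Kwan, and Sauermann \cite{FKS} obtained rate $\Omega(\eps)$
with list size $O(1/\eps)$. Brakensiek, Gopi, and Makam \cite{BGM} found the exact
trade-off, and \cite{GZ,AGGLZ} approached it over fields of size $O(n)$. We prove
nothing new in this case.

\paragraph{List-recovery of RS codes.}
Apart from \cite{GLSTW}, the first results beyond the Johnson bound are those of
Lund and Potukuchi \cite{LP} and of Goldberg, Shangguan, and Tamo \cite{GST}. Levi,
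Mosheiff, and Shagrithaya \cite{LMS} proved that random RS codes and random linear
codes have the same rate thresholds for local properties. Using this, Li and
Shagrithaya \cite{LS} reached capacity with constant list size. Brakensiek, Chen,
Dhar, and Zhang \cite{BCDZ} reduced the list size to
$(\ell/\eps)^{O(\eps/(\eps-R))}$ by an entropic Brascamp--Lieb inequality.

That bound is not linear in $\ell$ as stated, though tracking the constants in its
proof should give a linear list size at rate of order $\eps/\log(2\ell/\eps)$.
However, the reduction of \cite{LMS} requires $n=\Omega(L^2)$, so these results do
not apply once $\ell$ is much larger than $\sqrt n$. We use neither this reduction
nor the Brascamp--Lieb inequality.

\paragraph{Tree packings.}
The proofs in \cite{GLSTW,MPS,HS} all certify that a linear system is nonsingular
by finding disjoint spanning trees in a graph of coincidences. In \cite{MPS,HS},
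the extra $\log\log$ factor arises from connecting this graph with a random set of
coordinates. Our proof does not look for spanning trees.

\paragraph{Limitations of linear codes.}
Boxes of codewords with many common zeros were used to force large lists by Chen
and Zhang \cite{CZ}, Li and Shagrithaya \cite{LS}, and Hair and Sahai \cite{HS}.
Theorem~\ref{thm:lower} adapts their constructions, and we include it to show that
Theorem~\ref{thm:main} is sharp.

\subsection{Technical Overview}

\paragraph{Glued polynomials.}
Suppose that the evaluation points are algebraically independent, and that $X$ is
a set of polynomials of degree less than $k$ with many coincidences
$f(\alpha_i)=f'(\alpha_i)$. The intersection matrices of \cite{ST,GLSTW} describe
the tuples $(g_f)_{f\in X}$ of degree less than $k$ that have the same
coincidences. We consider such tuples of \emph{every} degree $D$, and write $h(D)$
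for the dimension of the space that they form.

The advantage is that these tuples form a ring, and $\mathbf f=(f)_{f\in X}$ lies
in it. Impose the coincidences one coordinate at a time. If a nonzero tuple $g$
already satisfies the conditions of the next coordinate identically in $x$, then
the product $\mathbf f g$ does not, because the members of $X$ are distinct. So
either many tuples of degree $D$, or many tuples of degree $D+k-1$, violate these
conditions.

Suppose for example that every member of $X$ takes part in a coincidence at every
coordinate. Then this argument shows that each coordinate multiplies the series
$\sum_Dh(D)z^D$ by at most $1-\frac12z^{k-1}(1-z)$. The series starts at
$|X|/(1-z)^2$, and it never falls below $1/(1-z)^2$. Taking $z=1-1/k$ gives
$n\le2ek\ln|X|$.

\paragraph{Handling errors.}
In general each polynomial takes part in coincidences at only some of the
coordinates, and we need $\ln\ell$ in place of $\ln|X|$. We therefore impose the
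coordinates in a random order, in three stages. The first stage brings the
dimensions down to $O(\ell n)$, because a tuple of low degree is then nearly
determined by its values on the lists. The second stage uses the argument above to
gain a further factor of $\Theta(\ell)$. In the third stage every coordinate still
lowers the dimension by at least one, and there is not enough dimension left.

Several ingredients have precedents. Tracking a solution space one coordinate at a
time appears in \cite{LMS}. Using some coordinates to pin down the codewords, and
the others to overdetermine them, is the strategy of \cite{FKS}. A loss of
$\log\ell$ in the rate from multiplying low-degree polynomials is familiar from
\cite{GUV}.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up notation, and Section~\ref{sec:generic} treats
generic evaluation points. Theorem~\ref{thm:xray} follows in
Section~\ref{sec:xray}. Section~\ref{sec:main} passes to finite fields and proves
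Theorem~\ref{thm:main}. Sections~\ref{sec:linear} and~\ref{sec:lower} prove
Theorems~\ref{thm:linear} and~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ and $\ln$ for the binary and natural
logarithms. Elements $\alpha_1,\dots,\alpha_n$ of a field $\K$, of any
characteristic, are \emph{generic} if they are algebraically independent over the
prime field of $\K$. Given lists $S_1,\dots,S_n\subseteq\K$ and $f\in\K[x]$, let
$\agr(f)$ be the number of $i$ with $f(\alpha_i)\in S_i$.

Let $Z_\tau\subseteq[n]$ contain each index independently with probability $\tau$.
For every real function $\phi$ on subsets of $[n]$, the product rule gives the
Margulis--Russo formula
\begin{equation}\label{eq:russo}
\frac{d}{d\tau}\E\,\phi(Z_\tau)
=\sum_{i=1}^n\E\big[\phi(Z_\tau\cup\{i\})-\phi(Z_\tau\setminus\{i\})\big].
\end{equation}

\subsection{Block Systems and Glued Polynomials}

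Let $X\subseteq\K[x]$ be a finite nonempty set of polynomials of degree less than
$k$.

\begin{definition}[Block systems]
An \emph{$\ell$-block system} on $X$ consists of a family $\cP_i$ of at most
$\ell$ pairwise disjoint subsets of $X$ for each $i\in[n]$. These subsets, called
\emph{blocks}, must have size at least two, and the members of a block of $\cP_i$
must take the same value at $\alpha_i$. Let $A_i$ be the union of the blocks of
$\cP_i$. For $f\in X$ and $Z\subseteq[n]$, put $w_Z(f)=|\{i\in Z:f\in A_i\}|$. The
\emph{weight} of $f$ is $w_{[n]}(f)$.
\end{definition}

\begin{definition}[Glued polynomials]
Fix a block system. For $Z\subseteq[n]$ and an integer $D$, let $E_Z(D)$ be the
$\K$-vector space of tuples $g=(g_f)_{f\in X}$ of polynomials of degree at most
$D$ such that
\[
g_f(\alpha_i)=g_{f'}(\alpha_i)\quad\text{whenever $i\in Z$ and $f,f'$ lie in the
same block of $\cP_i$.}
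\]
For $D<0$ this space is zero. The \emph{Hilbert function} is
$h_Z(D)=\dim_\K E_Z(D)$. For $A\subseteq X$, let $r_Z(D,A)$ be the dimension over
$\K(x)$ of the span of the restrictions $g|_A\in\K(x)^A$, for $g\in E_Z(D)$.
\end{definition}

Both $h_Z(D)$ and $r_Z(D,A)$ are nondecreasing in $D$ and nonincreasing in $Z$.

\section{Connection to Hilbert Functions and an Intermediate Result}
\label{sec:generic}

All of our positive results follow from the next theorem. Its bound depends on
neither $n$ nor $|X|$.

\begin{theorem}\label{thm:core}
Let $\alpha_1,\dots,\alpha_n\in\K$ be generic, and let $X$ be a finite nonempty
set of polynomials of degree less than $k$. In every $\ell$-block system on $X$,
some polynomial has weight at most
\[
\kappa(\ell):=16(k-1)\ln(16\ell).
\]
\end{theorem}

If $k=1$ there are no blocks, and the theorem is trivial. So assume that
$m:=k-1\ge1$. We begin with three elementary estimates.

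\begin{lemma}\label{lem:basic}
For every $Z\subseteq[n]$ and $D\ge0$, the following hold.
\begin{enumerate}
\item[\rm(a)] $h_Z(D)-h_Z(D-m)\le m\cdot r_Z(D,X)$.
\item[\rm(b)] If every polynomial has weight at least $t$, then
$\sum_{i=1}^n r_Z(D,A_i)\ge t\cdot r_Z(D,X)$.
\item[\rm(c)] $h_Z(D)\le\ell|Z|+\sum_{f\in X}\max\{0,\,D+1-w_Z(f)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map sending $g\in E_Z(D)$ to its vector of $x^D$-coefficients has kernel
$E_Z(D-1)$. So there are $p=h_Z(D)-h_Z(D-1)$ tuples for which these vectors are
linearly independent. Some $p\times p$ minor of these tuples has a nonzero
coefficient of $x^{pD}$, and hence $p\le r_Z(D,X)$. Sum this inequality over the
degrees $D,D-1,\dots,D-m+1$.

(b) Write a basis of $E_Z(D)$ as the rows of a matrix with columns indexed by $X$.
Choose a set $Y$ of $r_Z(D,X)$ columns that are independent over $\K(x)$. Then
$r_Z(D,A_i)\ge|A_i\cap Y|$, and $\sum_i|A_i\cap Y|\ge t|Y|$.

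(c) For each $i\in Z$ and each block of $\cP_i$, record the common value of
$g_f(\alpha_i)$ on that block. This defines a linear map on $E_Z(D)$ of rank at
most $\ell|Z|$. If $g$ is in its kernel, then each $g_f$ vanishes at $w_Z(f)$
prescribed distinct points.
\end{proof}

The main lemma says that a new coordinate imposes many new conditions. It is the
only place where algebraic independence is needed.

\begin{lemma}\label{lem:drop}
If $i\notin Z$ and $D\ge0$, then
\[
h_Z(D+m)-h_{Z\cup\{i\}}(D+m)\ \ge\ \tfrac12\,r_Z(D,A_i).
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be a matrix with entries in $\{0,\pm1\}$ that maps a vector indexed
by $A_i$ to its differences within the blocks of $\cP_i$. Its kernel
$C\subseteq\K(x)^{A_i}$ consists of the vectors that are constant on every block.
Let $B$ and $B'$ be the $\K(x)$-spans of the restrictions to $A_i$ of $E_Z(D)$ and
$E_Z(D+m)$, respectively.

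We first show that the left-hand side equals $\dim\Delta(B')$. Let $\K_Z$ be the
subfield of $\K$ generated by $\{\alpha_j:j\in Z\}$. The equations defining
$E_Z(D+m)$ have coefficients in $\K_Z$, so this space has a basis whose entries
lie in $\K_Z[x]$. Let $M(x)$ be the matrix whose columns are $\Delta(g|_{A_i})$,
for $g$ in this basis. The left-hand side is the rank of $M(\alpha_i)$. Since
$\alpha_i$ is transcendental over $\K_Z$, a minor of $M(x)$ vanishes at $\alpha_i$
only if it is the zero polynomial. So this rank equals the rank of $M(x)$ over
$\K(x)$, which is $\dim\Delta(B')$.

Next we bound $\dim\Delta(B')$ in two ways. Since $B\subseteq B'$,
\begin{equation}\label{eq:first}
\dim\Delta(B')\ \ge\ \dim B-\dim(B\cap C).
\end{equation}
The tuple $\mathbf f=(f)_{f\in X}$ lies in $E_Z(m)$. Entrywise multiplication by
$\mathbf f$ therefore maps $E_Z(D)$ into $E_Z(D+m)$, and so it maps $B$ into $B'$.
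Moreover, the $\K(x)$-linear map $c\mapsto\Delta(\mathbf f c)$ is injective on
$C$. Indeed, a nonzero $c\in C$ takes a nonzero value $\gamma$ on some block. That
block contains distinct polynomials $f$ and $f'$, and $\gamma f\ne\gamma f'$.
Hence
\begin{equation}\label{eq:second}
\dim\Delta(B')\ \ge\ \dim(B\cap C).
\end{equation}
Adding \eqref{eq:first} and \eqref{eq:second} proves the lemma, as
$\dim B=r_Z(D,A_i)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:core}}]
Suppose that every polynomial has weight at least $t$, where $t>16m\ln(16\ell)$.

We make two reductions. First, delete every coordinate that has no block, and let
$n\ge1$ denote the number of remaining coordinates. Second, mark two members of
each block, and delete from $X$ and from the blocks all polynomials that were
never marked. Each block keeps at least two members, and the weights of the
remaining polynomials do not change. So we may assume that
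\[
A_i\neq\emptyset\ \text{ for all } i\in[n],\qquad\text{and}\qquad|X|\le2\ell n.
\]

For $j\ge-1$ and $\tau\in[0,1]$, define
\[
H_j(\tau)=\E\,h_{Z_\tau}(jm).
\]
This is a polynomial in $\tau$. It is nonnegative, nonincreasing in $\tau$, and
nondecreasing in $j$, and $H_{-1}=0$. Put $J=\lceil\log(8\ell)\rceil$, so that
$8\ell\le2^J<16\ell$.

\medskip\noindent\emph{Stage 1: $0\le\tau\le1/4$.}
Let $Z=Z_{1/4}$. Every integer $y$ satisfies $\max\{0,y\}\le2^{y-1}$. Hence, for
each $f\in X$,
\[
\E\max\{0,\,Jm+1-w_Z(f)\}\ \le\ 2^{Jm}\,\E\,2^{-w_Z(f)}
\ \le\ (16\ell)^m(7/8)^t\ \le\ \frac1{16\ell},
\]
where the last step uses $(7/8)^t\le e^{-t/8}<(16\ell)^{-2m}$. By
Lemma~\ref{lem:basic}(c),
\begin{equation}\label{eq:stage1}
H_J(1/4)\ \le\ \frac{\ell n}4+\frac{2\ell n}{16\ell}\ \le\ \frac{\ell n}2 .
\end{equation}

\medskip\noindent\emph{Stage 2: $1/4\le\tau\le3/4$.}
Let $j\ge0$ and write $Z=Z_\tau$. We apply \eqref{eq:russo} and
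Lemma~\ref{lem:drop}, then monotonicity in $Z$, and then parts (b) and (a) of
Lemma~\ref{lem:basic}:
\begin{align*}
-H_{j+1}'(\tau)
&\ \ge\ \frac12\sum_{i=1}^n\E\,r_{Z\setminus\{i\}}(jm,A_i)
\ \ge\ \frac12\,\E\sum_{i=1}^n r_Z(jm,A_i)\\
&\ \ge\ \frac t2\,\E\,r_Z(jm,X)
\ \ge\ \frac t{2m}\big(H_j(\tau)-H_{j-1}(\tau)\big).
\end{align*}
Set $\Psi=\sum_{j=0}^J2^{-j}H_j$. Since $H_0'\le0$, we obtain
\[
-\Psi'\ \ge\ \frac t{2m}\sum_{j=0}^{J-1}2^{-j-1}(H_j-H_{j-1})
\ \ge\ \frac t{2m}\sum_{j=0}^{J-1}2^{-j-2}H_j
\ =\ \frac t{8m}\big(\Psi-2^{-J}H_J\big).
\]
By \eqref{eq:stage1}, we have $\Psi(1/4)\le\ell n$, and $2^{-J}H_J(\tau)\le n/16$
for all $\tau\ge1/4$. So $(\Psi(\tau)-n/16)\,e^{t\tau/(8m)}$ is nonincreasing on
$[1/4,3/4]$. It follows that
\[
\Psi(3/4)\ \le\ \frac n{16}+\ell n\,e^{-t/(16m)}\ <\ \frac n8 ,
\]
and therefore $H_1(3/4)\le2\Psi(3/4)<n/4$.

\medskip\noindent\emph{Stage 3: $3/4\le\tau\le1$.}
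For every $Z$, the all-ones tuple lies in $E_Z(0)$. As $A_i\ne\emptyset$, this
gives $r_Z(0,A_i)\ge1$. By Lemma~\ref{lem:drop}, the integer
$h_{Z\setminus\{i\}}(m)-h_{Z\cup\{i\}}(m)$ is positive for all $Z$ and $i$. Now
\eqref{eq:russo} gives $-H_1'\ge n$. Hence $H_1(1)\le H_1(3/4)-n/4<0$, which is
impossible.
\end{proof}

Removing polynomials of small weight one at a time gives a list-recovery bound.

\begin{corollary}\label{cor:generic}
Let $\alpha_1,\dots,\alpha_n\in\K$ be generic, and let
$S_1,\dots,S_n\subseteq\K$ have size at most $\ell$. Every finite nonempty set $X$
of polynomials of degree less than $k$ satisfies
\[
\sum_{f\in X}\agr(f)\ \le\ \sum_{i=1}^n|S_i|+\kappa(\ell)\,(|X|-1).
\]
\end{corollary}

\begin{proof}
We use induction on $|X|$. The case $|X|=1$ is clear. Otherwise, let $\cP_i$
consist of those sets $\{f\in X:f(\alpha_i)=s\}$, with $s\in S_i$, that have at
least two members. By Theorem~\ref{thm:core}, some $f$ has weight at most
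$\kappa(\ell)$. In all but at most $\kappa(\ell)$ of its agreements, $f$ takes a
value that no other member of $X$ takes at that coordinate. Delete $f$ from $X$,
and delete these values from their lists. The agreements of the other polynomials
do not change, and $\sum_i|S_i|$ drops by at least $\agr(f)-\kappa(\ell)$. The
induction hypothesis completes the proof.
\end{proof}

\begin{remark}
By Corollary~\ref{cor:generic}, a generic RS code is
$(1-\eps,\ell,L)$-list-recoverable whenever
\[
\frac{k-1}n<\frac1{16\ln(16\ell)}\cdot\frac{(L+1)\eps-\ell}{L},
\]
even if only the average agreement of the $L+1$ codewords is bounded below. The
last fraction is the generalized Singleton bound for list-recovery of Brakensiek,
Chen, Putterman, and Zhang \cite{BCPZ}. For fixed $\eps$, $\ell$ and $L$, it is
the best asymptotic rate of any code, linear or not.
\end{remark}

\section{Application to Discrete Tomography}\label{sec:xray}

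\begin{proof}[\textbf{Proof of Theorem~\ref{thm:xray}}]
Identify a point of $\mathbb R^k$ with the polynomial that has these coefficients.
The $i$-th projection is then evaluation at $\alpha_i$.

Suppose that distinct multisets $P$ and $P'$ have the same projections, and that
$|P|\le b$. After cancelling common points, we may assume that $P$ and $P'$ are
nonempty and have disjoint supports. Let $X$ be the union of the two supports. For
each $i$, partition $X$ according to the value at $\alpha_i$. Every part meets
both $P$ and $P'$, so there are at most $b$ parts, each of size at least two. This
is a $b$-block system in which every polynomial has weight $n>\kappa(b)$,
contradicting Theorem~\ref{thm:core}.
\end{proof}

\section{Optimal List-Recovery of RS Codes: Proof of the Main Theorem}
\label{sec:main}

Theorem~\ref{thm:main} follows from the next statement, by taking $\delta=1$ and
$k$ as large as allowed.

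\begin{theorem}\label{thm:detailed}
Let $\eps,\delta\in(0,1]$, let $n,k,\ell$ be positive integers, and let $q$ be a
prime power. Suppose that
\[
k-1\le\frac{\delta\eps n}{64\ln(16\ell)}
\qquad\text{and}\qquad
q>q_0:=n\,(2\ell/\eps)^{25\ell/(\delta\eps)} .
\]
Then a random $[n,k]$ RS code over $\F_q$ is
$(1-\eps,\ell,(1+\delta)\ell/\eps)$-list-recoverable with probability at least
$1-(q_0/q)^{\lceil\delta\eps n/4\rceil}$.
\end{theorem}

\subsection{Two Algebraic Lemmas}

We take a union bound over the possible patterns of agreement. To keep $q$ linear
in $n$, we use the fact that a pattern remains impossible after many coordinates
are deleted. This idea is due to Guo and Zhang \cite{GZ}; see also \cite{AGGLZ}.

In the first lemma, $y$ is a nonempty tuple of variables. We view a vector of
length $kN$ as a tuple of $N$ vectors of length $k$, and call it \emph{separated}
if these $N$ vectors are pairwise distinct.

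\begin{lemma}\label{lem:special}
Let $M(y)$ be a matrix over $\F_q[y]$ with $kN$ columns, whose kernel over
$\F_q(y)$ contains no separated vector. Then $M(y)$ has a nonzero minor $Q(y)$
with the following property: if $\alpha$ is a point over $\F_q$ and
$Q(\alpha)\ne0$, then the kernel of $M(\alpha)$ contains no separated vector.
\end{lemma}

\begin{proof}
A vector space over an infinite field is not a finite union of proper subspaces.
So there are $a\ne b$ such that $v_a=v_b$ for all $(v_1,\dots,v_N)$ in the kernel
of $M(y)$. Let $M^+(y)$ be obtained by appending the $k$ rows that express
$v_a=v_b$. Then $M(y)$ and $M^+(y)$ have the same rank $\rho\ge1$. Let $Q$ be a
nonzero $\rho\times\rho$ minor of $M(y)$. If $Q(\alpha)\ne0$, then $M(\alpha)$ has
rank at least $\rho$, while $M^+(\alpha)$ has rank at most $\rho$. So these two
matrices have the same kernel.
\end{proof}

The second lemma is an instance of the footprint bound \cite{GH}.

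\begin{lemma}\label{lem:footprint}
Let $\cB\subseteq\F_q^n$, and let $r\in[n]$ and $d\ge1$ be integers. Suppose that
for every $T\subseteq[n]$ of size $r-1$ there is a nonzero polynomial
$Q_T\in\F_q[y_i:i\notin T]$ that vanishes on $\cB$ and has degree at most $d$ in
each variable. Then $|\cB|\le\binom nr d^{\,r}q^{n-r}$.
\end{lemma}

\begin{proof}
Order the monomials lexicographically, and reduce modulo the polynomials
$y_i^q-y_i$ and $Q_T$. This shows that the $|\cB|$-dimensional space of functions
$\cB\to\F_q$ is spanned by those monomials that have all exponents below $q$ and
are not divisible by the leading monomial of any $Q_T$. Such a monomial has at
least $r$ exponents below $d$. Otherwise some set $T$ of size $r-1$ would contain
the positions of all these exponents, and the leading monomial of $Q_T$ would
divide it. So there are at most $\binom nr d^{\,r}q^{n-r}$ such monomials.
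\end{proof}

\subsection{Proof of Theorem~\ref{thm:detailed}}

\begin{proof}
Replacing $\eps$ by $\lceil\eps n\rceil/n$ preserves the hypotheses and
strengthens the conclusion. So we may assume that $t=\eps n$ is an integer. Put
\[
N=\lfloor(1+\delta)\ell/\eps\rfloor+1,\qquad r=\lceil\delta t/4\rceil .
\]
The hypothesis on $k$ gives $\kappa(\ell)\le\delta t/4$ and $k\le t$.

A \emph{pattern} is a map $\omega:[N]\times[n]\to\{0,1,\dots,\ell\}$ such that
each row $\omega(a,\cdot)$ has exactly $t$ nonzero entries. There are
$\big(\binom nt\ell^t\big)^N\le(e\ell/\eps)^{tN}$ patterns. Let $\cB_\omega$ be
the set of $\alpha\in\F_q^n$ for which there are distinct polynomials
$f_1,\dots,f_N\in\F_q[x]$ of degree less than $k$ with
\begin{equation}\label{eq:pattern}
f_a(\alpha_i)=f_b(\alpha_i)\quad\text{whenever}\quad
\omega(a,i)=\omega(b,i)\ne0 .
\end{equation}
If the RS code on $\alpha$ fails to be list-recoverable as claimed, then
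$\alpha\in\cB_\omega$ for some $\omega$. To see this, take $N$ codewords in the
output list, select $t$ agreements for each, and record which element of the input
list is used.

Fix $\omega$ and a set $T\subseteq[n]$ of size $r-1$. Consider the equations
\eqref{eq:pattern} for $i\notin T$, with a variable $y_i$ in place of $\alpha_i$.
They form a linear system in the $kN$ coefficients of $f_1,\dots,f_N$. We can
write it with at most $N$ rows for each $i$, whose entries are $0$ or $\pm y_i^j$
with $j<k$.

Suppose that this system had a separated solution over $\F_q(y_1,\dots,y_n)$. We
would obtain $N$ distinct polynomials, and lists of size at most $\ell$ at generic
points, such that each polynomial has at least $t-(r-1)>t-\delta t/4$ agreements.
Corollary~\ref{cor:generic} would give
$N(t-\delta t/4)\le\ell n+N\delta t/4$, and so
\[
N\le\frac{\ell}{\eps(1-\delta/2)}\le\frac{(1+\delta)\ell}{\eps}.
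\]
This contradicts the choice of $N$.

Lemma~\ref{lem:special} now provides a nonzero minor $Q_T$ that vanishes on
$\cB_\omega$. It involves no $y_i$ with $i\in T$, and has degree at most $kN$ in
each variable. By Lemma~\ref{lem:footprint}, and since $k/r\le t/r\le4/\delta$,
\[
\frac{|\cB_\omega|}{q^n}\ \le\ \Big(\frac{en}r\cdot\frac{kN}q\Big)^r
\ \le\ \Big(\frac{4enN}{\delta q}\Big)^r .
\]

It remains to sum over the patterns. As $q>q_0\ge8n/(\delta\eps)$, the number of
tuples with distinct entries is at least
$(q-n)^n\ge q^ne^{-2n^2/q}\ge q^ne^{-r}$. Let $\lambda=\ell/(\delta\eps)\ge1$, so
that $N/\delta\le3\lambda$ and $tN\le12\lambda r$. The failure probability is then
at most
\[
e^r\Big(\frac{e\ell}\eps\Big)^{tN}\Big(\frac{4enN}{\delta q}\Big)^r
\ \le\ \left(\frac nq\cdot12e^2\lambda\cdot
\Big(\frac{e\ell}\eps\Big)^{12\lambda}\right)^{r}
\ \le\ \Big(\frac{q_0}q\Big)^r .
\]
The last step uses $12e^2\lambda\le2^{7\lambda}$ and
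$e\ell/\eps\le(2\ell/\eps)^{3/2}$.
\end{proof}

\section{Extension to Random Linear Codes}\label{sec:linear}

A generic linear code can be specialized to a generic RS code, but distinct
messages may merge in the process. We therefore apply
Corollary~\ref{cor:generic} recursively, to the clusters of messages that merge.

\begin{proposition}\label{prop:linear}
Let $G$ be an $n\times k$ matrix of independent variables, let
$X\subseteq\F_q(G)^k$ be a set of $N\ge1$ vectors, and let
$S_1,\dots,S_n\subseteq\F_q(G)$ have size at most $\ell$. Then
\[
\sum_{v\in X}\big|\{i:(Gv)_i\in S_i\}\big|\ \le\ \ell n+144(k-1)N\log(2\ell).
\]
\end{proposition}

\begin{proof}
Let $\alpha_i$, $G'_{ij}$ and $z$ be new variables, and let $\K=\F_q(\alpha,G')$.
The elements $\alpha_i^{j-1}+zG'_{ij}$ are algebraically independent over $\F_q$.
Substituting them for the $G_{ij}$ embeds $\F_q(G)$ in $\K(z)$.

\medskip\noindent\emph{A tree of clusters.}
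Let $Y\subseteq X$ have at least two members. Subtract one member of $Y$ from all
of them. Then scale by a power of $z$ so that no entry has a pole at $z=0$, and
some entry is nonzero there. Setting $z=0$ turns each $v\in Y$ into the
coefficient vector of a polynomial over $\K$ of degree less than $k$. Let
$f_1,\dots,f_p$ be the distinct polynomials obtained, and let $Y_1,\dots,Y_p$ be
the corresponding parts of $Y$, ordered so that $Y_1$ is a largest part. Then
$p\ge2$, and
\begin{equation}\label{eq:merge}
v\in Y_a,\quad v'\in Y_b,\quad(Gv)_i=(Gv')_i
\qquad\Longrightarrow\qquad f_a(\alpha_i)=f_b(\alpha_i).
\end{equation}
Call $Y_1,\dots,Y_p$ the \emph{children} of $Y$, and call $Y_2,\dots,Y_p$
\emph{light}. Starting from $X$ and repeating, we obtain a tree whose leaves are
the singletons.

Let $u_i(Y)$ be the number of elements of $S_i$ of the form $(Gv)_i$ with
$v\in Y$. It is at most $\langle Y\rangle:=\min\{|Y|,\ell\}$. For an internal node
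$Y$, let
\[
\Lambda(Y)=\sum_{i=1}^n\Big(\sum_{a=1}^pu_i(Y_a)-u_i(Y)\Big).
\]
By telescoping, the sum that we must bound equals
$\sum_iu_i(X)+\sum_Y\Lambda(Y)$. The first term is at most $\ell n$.

\medskip\noindent\emph{The loss at one node.}
For an integer $s\ge1$, put
\[
I_s=\{a:\langle Y_a\rangle\ge s\},\qquad
I_{i,s}=\{a:u_i(Y_a)\ge s\}\subseteq I_s,\qquad
S_{i,s}=\{f_a(\alpha_i):a\in I_{i,s}\}.
\]
Then $\sum_au_i(Y_a)=\sum_s|I_{i,s}|$. By \eqref{eq:merge}, children with
different values $f_a(\alpha_i)$ use disjoint sets of elements of $S_i$. Hence
\[
u_i(Y)\ \ge\ \sum_{\gamma}\ \max_{a:\,f_a(\alpha_i)=\gamma}u_i(Y_a)
\ =\ \sum_s|S_{i,s}| ,
\]
where $\gamma$ ranges over the values $f_a(\alpha_i)$. Since $|S_{i,s}|$ is
nonincreasing in $s$, this also shows that $|S_{i,s}|\le\langle Y\rangle/s$.

For each $s\le\langle Y_1\rangle$, apply Corollary~\ref{cor:generic} to
$\{f_a:a\in I_s\}$ and the lists $S_{i,s}$. This gives
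\[
\sum_{i=1}^n\big(|I_{i,s}|-|S_{i,s}|\big)\ \le\
16(k-1)\ln\Big(\frac{16\langle Y\rangle}s\Big)\,(|I_s|-1).
\]
For larger $s$ all these sets are empty. Sum over $s$, and use $j!\ge(j/e)^j$ and
$\ln(16e)<4$. We obtain
\begin{equation}\label{eq:loss}
\Lambda(Y)\ \le\ 16(k-1)\sum_{a=2}^p\langle Y_a\rangle
\Big(4+\ln\frac{\langle Y\rangle}{\langle Y_a\rangle}\Big).
\end{equation}

\medskip\noindent\emph{Summing over the tree.}
The sum in \eqref{eq:loss} has one term for each light child. For a light node of
size at most $\ell$, divide its term equally among its members. A light node has
at most half the size of its parent, so each $v\in X$ lies in at most
$\log(2\ell)$ such nodes. Along the path from $\{v\}$ to the root, the logarithms
in \eqref{eq:loss} add up to at most $\ln\ell$. So $v$ receives at most
$4\log(2\ell)+\ln\ell$.

A light node of size greater than $\ell$ contributes $4\ell$. The nodes of size
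greater than $\ell$ form a subtree with at most $N/\ell$ leaves, since these
leaves are disjoint sets. Following first children leads from distinct light nodes
of this subtree to distinct leaves of it. So these nodes contribute at most $4N$
in total. Altogether,
\[
\sum_Y\Lambda(Y)\ \le\ 16(k-1)N\big(4\log(2\ell)+\ln\ell+4\big)
\ \le\ 144(k-1)N\log(2\ell).\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:linear}}]
Let $t=\lceil\eps n\rceil$, and define patterns as in Section~\ref{sec:main}.
There are at most $(\ell+1)^{nN}$ of them. For a pattern $\omega$, consider the
equations $(Gv_a)_i=(Gv_b)_i$ for all $a,b,i$ with
$\omega(a,i)=\omega(b,i)\ne0$.

If this system had a separated solution over $\F_q(G)$, then
Proposition~\ref{prop:linear} would give $N\eps n\le\ell n+N\delta\eps n/2$. This
would imply $N\le(1+\delta)\ell/\eps$, which is false. So
Lemma~\ref{lem:special} provides a nonzero minor that vanishes at every matrix
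over $\F_q$ for which the system has a separated solution. This minor has total
degree at most $kN$. By the Schwartz--Zippel lemma, it vanishes at a random matrix
with probability at most $kN/q$. A union bound over the patterns completes the
proof.
\end{proof}

\section{A Matching Upper Bound on the Rate}\label{sec:lower}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lower}}]
Let $t=\eps n$. Any $k-1$ coordinates are zeros of some nonzero codeword. If
$k>t$, the $q>L$ multiples of such a codeword all agree with the lists $\{0\}$ in
at least $t$ places. Hence $k\le t$.

Given sets $B_1,\dots,B_d\subseteq[n]$ of size at most $k-1$, choose nonzero
codewords $g_0,\dots,g_d$ such that $g_j$ vanishes on $B_j$ for each $j\in[d]$.
For scalars $c_0,\dots,c_d$, the \emph{cube} on $B_1,\dots,B_d$ has the $2^d$
\emph{vertices}
\[
c_0g_0+\sum_{j\in U}c_jg_j,\qquad U\subseteq[d].
\]
At a coordinate that lies in $p$ of the sets $B_j$, the vertices take at most
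$2^{d-p}$ values, whatever the scalars are.

Now take several cubes, and choose all their scalars independently and uniformly.
Two given vertices coincide with probability at most $1/q$. As
$q>\binom{L+1}2$, any $L+1$ given vertices are distinct for some choice of the
scalars. Therefore, if lists of size at most $\ell$ can accommodate every cube in
$t$ coordinates, then the total number of vertices is at most $L$.

(a) Let $d_0=\lfloor\log\ell\rfloor$ and $d=d_0+\lfloor d_0(k-1)/t\rfloor$. Take
$\lfloor n/t\rfloor$ disjoint sets of $t$ coordinates. Order each set cyclically,
and place on it one cube for which $B_1,\dots,B_d$ are consecutive intervals of
length $k-1$. Every coordinate of the set lies in at least
$\lfloor d(k-1)/t\rfloor\ge d-d_0$ of these intervals. So the cube takes at most
$2^{d_0}\le\ell$ values there. Hence
\[
\frac{A\ell n}t\ \ge\ L\ \ge\ \Big\lfloor\frac nt\Big\rfloor2^d
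\ \ge\ \frac{\ell n}{8t}\,2^{d_0(k-1)/t},
\]
which proves (a).

(b) Let $d=\lfloor\frac12\log\ell\rfloor\ge1$ and $s=\min\{t,(k-1)d\}$. Write out
the sequence $1,\dots,n$ a total of $\lfloor\ell/2^d\rfloor$ times. Each term
stands for $2^d$ places in the list of that coordinate. Cut the sequence into as
many segments of length $2t-s$ as possible, discarding any remainder.

To each segment assign two cubes. One uses the first $t$ terms of the segment, and
the other uses the last $t$ terms. In each case these are $t$ distinct
coordinates. For both cubes, choose $B_1,\dots,B_d$ to cover the $s$ shared terms.
At a shared term each cube takes at most $2^{d-1}$ values, so the two cubes fit
there together. Since $2^d\le\sqrt\ell$, we get
\[
L\ \ge\ 2^{d+1}\left\lfloor\frac{n\lfloor\ell/2^d\rfloor}{2t-s}\right\rfloor
\ \ge\ \frac{n(\ell-2^d)}{t-s/2}-2^{d+1}
\ \ge\ \Big(1-\frac3{\sqrt\ell}\Big)\frac{\ell n}{t-s/2}.
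\]
We have $3/\sqrt\ell\le\delta/2$ and $L\le(1+\delta)\ell n/t$. So
$1-s/(2t)\ge(1-\delta/2)/(1+\delta)$, which gives $s<3\delta t\le t$. In
particular $s=(k-1)d$, and (b) follows.
\end{proof}

\section{Future Directions and Open Questions}

We have determined the best rate for linear output list size up to a constant
factor, for all block lengths, over large fields. Three questions remain.

\paragraph{Can the field size be polynomial in $n$ and $\ell$?}
Our field size is exponential in $\ell$ because of the union bound over patterns.
We do not know how to avoid this when $\ell$ is much larger than $n$, even for
$k=2$.

\paragraph{What is the right constant?}
We did not optimize the constant in Theorem~\ref{thm:core}. A cube on $d$ disjoint
sets of size $k-1$ gives a $2^{d-1}$-block system in which every weight is
$d(k-1)$. So $\kappa(\ell)$ cannot be replaced by anything smaller than
$(k-1)\log(2\ell)$ when $\ell$ is a power of two. For $k=2$, the optimal constant
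bears on the base of the exponential in the reconstruction problem of \cite{MPS}.

\paragraph{Efficient list-recovery?}
Our results are combinatorial. The spaces $E_Z(D)$ depend on the unknown output
list, so the proof does not suggest an algorithm. Can these codes be
list-recovered efficiently at rate $\Omega(\eps/\log2\ell)$?

\end{document}
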